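\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wick}[1]{{:}#1{:}}

\title{Homogenization of rough differential equations\\ driven by fractional Brownian motion}
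\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ solve a rough differential equation on a compact manifold, with bracket-generating vector fields, driven by a fractional Brownian motion with Hurst index $H\in(\frac14,1)$, $H\ne\frac12$. We find the long-time scaling limit of every rough integral $\int g(Y)\circ\mathrm{d}\mathbf{B}$, and in particular we prove the periodic homogenization theorem for such equations. For $H<\frac12$ the limit is a Brownian motion, although the noise is subdiffusive. Its variance vanishes only if the integral is an exact differential plus a linear function of time and noise; for an equation with periodic coefficients, the effective diffusion matrix is zero if and only if the vector fields commute. For $H>\frac12$ the limit is governed by the mean growth rate $b(\lambda)$ of the integral under a constant forcing $\lambda$. We show that $b$ is smooth, and that its first non-vanishing derivative at the origin decides whether the limit is a fractional Brownian motion, a Hermite process or a Brownian motion.
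\end{abstract}

\section{Introduction}

The theory of rough paths gives a meaning to the equation
\begin{equation}\label{rde}
\mathrm{d}Y_t=V_0(Y_t)\dd t+\sum_{i=1}^d V_i(Y_t)\circ\mathrm{d}\mathbf{B}^i_t
\end{equation}
when $B$ is a fractional Brownian motion with Hurst index $H>\frac14$ and $\mathbf{B}$ is its canonical lift \cite{CQ,FV}. It also defines integrals along the solution,
\begin{equation}\label{A}
A_t=\int_0^t g_0(Y_s)\dd s+\sum_{i=1}^d\int_0^t g_i(Y_s)\circ\mathrm{d}\mathbf{B}^i_s .
\end{equation}
In this paper $Y$ takes values in a compact manifold $M$ and all coefficients are smooth. If $M$ is a torus and $g_j=w\cdot V_j$, then $A_t$ is the displacement, in the direction $w$, of a particle moving in a periodic medium. Other choices of $g$ give time averages and winding numbers.

For $H=\frac12$ the behaviour of $A$ at large times is classical. The It\^o--Stratonovich formula splits $A$ into a martingale and a time integral, a Poisson equation converts the fluctuations of the second into a martingale as well, and the law of large numbers and central limit theorem follow \cite{BLP,HPa,Man}. Cass and Lim \cite{CL1,CL2} extended the first of these steps to all $H>\frac14$. When $V_0=0$ and $g_0=0$, their formula for the equation satisfied by $(g(Y),Y)$ reads
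\begin{equation}\label{CL}
A_T=\delta^B\big(g(Y)\mathbf{1}_{[0,T]}\big)+H\int_0^T\sum_{i=1}^d (V_ig_i)(Y_t)\,t^{2H-1}\dd t+U_T .
\end{equation}
Here $\delta^B$ is the Skorohod integral. The term $U_T$ integrates $\sum_i\nabla g_i(Y_t)[J_{t\leftarrow s}V_i(Y_s)-V_i(Y_t)]$ over $s<t$ against the covariance of $B$, where $J$ is the Jacobian of the flow; it disappears if the vector fields commute. The remaining steps have no such counterpart. The Skorohod integral is not a martingale, there is no generator, and $U_T$ involves the Jacobian over the whole past, which may grow exponentially.

Accordingly, the limit theorems known to us concern special situations. Komorowski, Novikov and Ryzhik \cite{KNR} treat a periodic shear flow with additive noise, for which $Y$ is an explicit functional of $B$, and find a diffusive limit for $H<\frac12$. In the work of Hairer and Li \cite{HL1,HL2} the fast variable is a Markov process, and in that of Gehringer and Li \cite{GL} it is Gaussian. Li and Sieber \cite{LS} prove an averaging principle for a fast variable with additive fractional noise and a contractivity assumption. For general equations there is an ergodic theory \cite{Hai,HPi}, with a rate of convergence $t^{-1/8+\varepsilon}$ for $H>\frac13$ \cite{DPT}, but that rate is too slow to give the fluctuations.

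We determine these fluctuations, assuming only that $V_1,\dots,V_d$ and their Lie brackets span the tangent spaces of $M$. Let $b(\lambda)$ be the almost sure limit of $A_t/t$ when $B_t$ is replaced by $B_t+\lambda t$. We show that $b$ exists and is smooth, and we let $m\ge1$ be the order of its first non-vanishing derivative at $0$. Theorem \ref{main} gives the following scaling limits for $A_t-b(0)t$.
\begin{center}
\begin{tabular}{lll}
regime & scale at time $T$ & limit\\ \hline
$H<\frac12$ & $T^{1/2}$ & Brownian motion\\
$H>\frac12$, $m=1$ & $T^H$ & $\nabla b(0)\cdot B$\\
$H>\frac12$, $m\ge2$, $m(1-H)<\frac12$ & $T^{1-m(1-H)}$ & Hermite process of order $m$\\
$H>\frac12$, $m(1-H)=\frac12$ & $(T\log T)^{1/2}$ & Brownian motion\\
$H>\frac12$, $m(1-H)>\frac12$ & $T^{1/2}$ & Brownian motion
\end{tabular}
\end{center}
The theorem also identifies every case in which the limit is degenerate. There are three difficulties, and the paper is arranged around them.
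\begin{enumerate}[(i)]
\item The solution is not a Markov process. We write $B$ as a Gaussian process plus independent smooth perturbations, supported in widely spaced blocks of time. Given the first summand, $Y$ is a Markov chain in a random environment (cf. \cite{Kif}) which satisfies Doeblin's condition in many of the blocks. The deterministic input is prepared in Section \ref{sec:control}. In Section \ref{sec:memory} we deduce that $Y$ forgets its initial state faster than any power of time. No bound on the Jacobian is used.

\item The noise itself forgets its past only at a polynomial rate. Seen from a distant window of time, however, the past acts almost as a constant force. In Section \ref{sec:response} we combine this with the Wiener chaos expansion to show that the long memory of $A$ is encoded in the Taylor coefficients of $b$. This is modelled on the expansion of Ho and Hsing \cite{HH} for functions of a long-memory linear process. Once finitely many Wick polynomials in the noise are subtracted, the martingale methods of \cite{Gor,MW,PU} apply.

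\item One has to decide when the limiting variance is zero. For $H>\frac12$ we bound it from below by conditioning on the positions at integer times, as is done for inhomogeneous Markov chains \cite{DS}. For $H<\frac12$ this is not available, since the spectral density of the noise vanishes at the origin. We use instead an argument in the manner of Liv\v{s}ic \cite{Liv}, which compares two trajectories with the same past and the same future.
\end{enumerate}

Section \ref{sec:main} contains the main theorem and its applications. The principal one is to periodic coefficients with $H<\frac12$. There the solution spreads at the normal diffusive rate, and so faster than the noise that drives it, unless all the vector fields commute. Commutativity, which removes the term $U_T$ from \eqref{CL}, is thus exactly the condition under which the motion remains subdiffusive.

\section{Preliminaries}

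We fix $H\in(\frac14,1)\setminus\{\frac12\}$. Positive constants $c,C$ may change from line to line, and $\|\cdot\|_r$ is the norm of $L^r(\PP)$. The symbol $\Rightarrow$ denotes convergence in law for the uniform topology on $[0,1]$, and $W$ is a standard Brownian motion.

\subsection{Fractional Brownian motion}

Let $B$ be a two-sided fractional Brownian motion in $\R^d$ with independent components, so that the increments $B_{s,t}=B_t-B_s$ satisfy $\E(B^i_{s,t})^2=|t-s|^{2H}$. Only increments play a role, and we identify paths that differ by a constant. We write $\theta$ for the shift by one unit of time, $\cB_I$ for the $\sigma$-algebra generated by the increments in an interval $I$, and $B^\lambda_t=B_t+\lambda t$ for $\lambda\in\R^d$.

Let $\cH_1(I)$ be the completion of the $\R^d$-valued step functions supported in $I$ for the norm
\[
\|f\|^2=\E\Big(\int f\cdot\mathrm{d}B\Big)^2=c_H\int_\R|\hat f(z)|^2|z|^{1-2H}\dd z .
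\]
A \emph{control} on $[s,t]$ is a path $h$ with $\dot h\in C_c^\infty((s,t);\R^d)$. Controls belong to the Cameron--Martin space $\cH$, and $\|h\|_\cH^2$ is a constant multiple of $\int|\hat{\dot h}(z)|^2|z|^{2H-1}\dd z$.

\begin{lemma}\label{kernels}
\begin{enumerate}[(a)]
\item If $I$ has length $|I|\ge1$, $f\in\cH_1(I)$ and $\varphi\in C^1(I)$, then $|\int_I f\varphi|\le C|I|\,\|\varphi\|_{C^1}\|f\|$.
\item If $I,I'$ are unit intervals at distance $r\ge1$, then $|\langle f,f'\rangle|\le Cr^{2H-2}\|f\|\|f'\|$ for $f\in\cH_1(I)$ and $f'\in\cH_1(I')$.
\item For fixed controls $h,h'$ on $[0,1]$ and $r\ge1$, $|\langle h,h'(\cdot-r)\rangle_\cH|\le Cr^{-2H}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\varphi$ to a Lipschitz function supported within distance $1$ of $I$. Then
\[
\int|\hat\varphi|^2|z|^{2H-1}\dd z\le C\big(\|\varphi\|_{L^1}^2+\|\varphi\|_{L^2}^2+\|\varphi'\|_{L^2}^2\big),
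\]
and (a) follows from the Cauchy--Schwarz inequality. In (b) the inner product equals $H(2H-1)\iint f(s)\cdot f'(t)|t-s|^{2H-2}\dd s\dd t$, and we apply (a) in each variable. Part (c) holds because the Fourier transform of $|z|^{2H-1}$ is a multiple of $|t|^{-2H}$ away from the origin.
\end{proof}

The next lemma extracts independent pieces from $B$.

\begin{lemma}\label{split}
Let $E$ be a finite-dimensional space of controls on $[0,1]$ and let $C_0>0$. There is a centred non-degenerate Gaussian law on $E$ with the following property. If $N,\ell\ge1$ are integers with $\sum_{k=1}^{N-1}(k\ell)^{-2H}\le C_0$, then $B$ can be realized as
\begin{equation}\label{splitting}
B=\bar B+\sum_{k=0}^{N-1}\xi_k(\cdot-k\ell),
\end{equation}
where the $\xi_k$ have that law, $\bar B$ is a centred Gaussian process, and $\bar B,\xi_0,\dots,\xi_{N-1}$ are independent. Moreover:
\begin{enumerate}[(a)]
\item the law of $\bar B$ is equivalent to that of $B$, and its covariance is at least half that of $B$;
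\item the law of the increments of $\bar B$ in the block $[k\ell,k\ell+1]$ does not depend on $k,\ell,N$;
\item increments in different blocks have the same covariance for $\bar B$ as for $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(h_l)$ be a basis of $E$, and let $\Gamma$ be the Gram matrix in $\cH$ of the paths $h_{k,l}=h_l(\cdot-k\ell)$. By Lemma \ref{kernels}(c) its norm is bounded in terms of $E$ and $C_0$. We can therefore choose $\varsigma=\varsigma(E,C_0)>0$ with $\varsigma^2\le\frac12\Gamma^{-1}$.

Projecting on the span of the $h_{k,l}$ gives $B=B^\perp+\sum\zeta_{k,l}h_{k,l}$, where $\zeta$ has covariance $\Gamma^{-1}$ and is independent of $B^\perp$. Realize $\zeta$ as the sum of independent Gaussian vectors $\zeta'$ and $(\xi_{k,l})$, with covariances $\Gamma^{-1}-\varsigma^2$ and $\varsigma^2$ times the identity. Put $\bar B=B^\perp+\sum\zeta'_{k,l}h_{k,l}$ and $\xi_k=\sum_l\xi_{k,l}h_l$. Then (a) holds because $\zeta'$ has covariance at least $\frac12\Gamma^{-1}$. The covariance of $\bar B$ is that of $B$ minus $\varsigma^2\sum h_{k,l}\otimes h_{k,l}$, which gives (b) and (c).
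\end{proof}

\subsection{Wiener chaos}

Let $I$ be a bounded interval with $|I|\ge1$. A $\cB_I$-measurable $F\in L^2$ has an expansion $F=\sum_jI_j(f_j)$ with symmetric kernels $f_j\in\cH_1(I)^{\otimes j}$, and $\|F\|_2^2=\sum_j j!\|f_j\|^2$; see \cite{Nua}. The map $\Lambda f=\int_If$, from $\cH_1(I)$ to $\R^d$, has norm at most $C|I|$ by Lemma \ref{kernels}(a). The Cameron--Martin formula gives
\begin{equation}\label{Stransform}
\E F(B^\lambda)=\sum_{j\ge0}\big\langle\Lambda^{\otimes j}f_j,\lambda^{\otimes j}\big\rangle .
\end{equation}
Let $\wick{x^{\otimes k}}$ be the $k$-th Hermite tensor of $x\in\R^d$. Since $B_{0,1}$ is a standard Gaussian vector, $\E\,\wick{(B_{0,1}+\lambda)^{\otimes k}}=\lambda^{\otimes k}$.

Put $H_k=1-k(1-H)$. If $H_k>\frac12$, the (tensor-valued) Hermite process of order $k$ is the $L^2$ limit
\[
Z^{(k)}_t=\lim_{n\to\infty}n^{k-1}\sum_{0\le j<nt}\wick{B_{j/n,(j+1)/n}^{\otimes k}} .
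\]
Thus $Z^{(1)}=B$, and for $d=1$ the process $Z^{(2)}$ is a Rosenblatt process.

\begin{proposition}\label{wick}
Let $H>\frac12$, let $Q$ be a symmetric $k$-tensor, and put $S_n=\sum_{0\le j<n}\langle Q,\wick{B_{j,j+1}^{\otimes k}}\rangle$.
\begin{enumerate}[(a)]
\item If $H_k>\frac12$, then $\|S_n\|_2\le Cn^{H_k}$ and $n^{-H_k}S_{\lfloor n\cdot\rfloor}\Rightarrow\langle Q,Z^{(k)}\rangle$.
\item If $H_k=\frac12$, then $\|S_n\|_2^2\le Cn\log(2n)$ and $(n\log n)^{-1/2}S_{\lfloor n\cdot\rfloor}\Rightarrow\sigma W$, where $\sigma^2=2\,k!\,|Q|^2(H(2H-1))^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $d=1$ this is due to \cite{DM,Taq,BM}. In general the chaos kernel of $S_n$ is the tensor product of $Q$ with the scalar kernel. The variances, and the $L^2$ convergence of the rescaled sums in (a), therefore carry over. So does the vanishing of the normalized contractions, which is equivalent to the convergence of finite-dimensional distributions in (b); see \cite[Chapters 5 and 6]{NP}. Tightness follows from the variance bounds and hypercontractivity.
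\end{proof}

\subsection{Rough differential equations}

The following assumption is in force throughout.

\begin{condition}\label{cond}
$M$ is a compact connected smooth manifold without boundary, of dimension $e$. The vector fields $V_0,\dots,V_d$ and the functions $g_0,\dots,g_d$ are smooth. The Lie algebra generated by $V_1,\dots,V_d$ spans the tangent space at every point.
\end{condition}

Embedding $M$ in a Euclidean space and extending the coefficients with compact support, we regard $(Y,A)$ as the solution of one rough differential equation. Fix $p\in(1/H,4)$, with $p<2$ if $H>\frac12$. For a geometric $p$-rough path $\mathbf{x}$ on $[0,1]$, let $\Phi(y,\mathbf{x})$ and $\alpha(y,\mathbf{x})$ be the values of $Y_1$ and $A_1$ when $Y_0=y$ and $\mathbf{x}$ is the driving signal. We write $T_h\mathbf{x}$ for the translation of $\mathbf{x}$ by a smooth path $h$, and $\mathbf{0}$ for the constant rough path. We use three facts from \cite[Chapters 10, 11 and 15]{FV}.
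\begin{enumerate}[(R1)]
\item On a bounded interval $I$ the lift $\mathbf{B}$ is $\cB_I$-measurable, its $p$-variation norm has moments of all orders, and $\mathbf{0}$ lies in the support of its law. Almost surely, the lift of $B+h$ is $T_h\mathbf{B}$ for all smooth $h$.
\item If $E$ is a finite-dimensional space of smooth paths, then $h\mapsto(\Phi,\alpha)(y,T_h\mathbf{x})$ is smooth on $E$. This map depends continuously on $(y,\mathbf{x})$ in the topology of $C^1_{\mathrm{loc}}$.
\item Uniformly in $y$, $\sup_{t\le1}|A_t|\le C(1+\|\mathbf{x}\|^p_{p\text{-var}})$.
\end{enumerate}
Let $\Phi_{s,t}$ and $\Phi^\lambda_{s,t}$ be the flows of diffeomorphisms of $M$ driven by $B$ and by $B^\lambda$. Driving by $B^\lambda$ amounts to replacing $V_0$ by $V_0+\sum\lambda_iV_i$ and $g_0$ by $g_0+\sum\lambda_ig_i$, which preserves Condition \ref{cond}.

An $M$-valued random variable is \emph{admissible at time $s$} if its conditional law given $B$ is $\cB_{(-\infty,s]}$-measurable. A \emph{stationary solution} is a probability measure $\mu_\omega(\mathrm{d}y)\PP(\mathrm{d}\omega)$ which is invariant under the invertible map $\Theta(y,\omega)=(\Phi_{0,1}(\omega)y,\theta\omega)$, and for which $Y_0=y$ is admissible at time $0$.

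Stationary solutions exist \cite{Cra}. Indeed, fix once and for all a point $y_*\in M$. The random measures $n^{-1}\sum_{L<n}\delta_{\Phi_{-L,0}y_*}$ have a weak$^*$ limit point in the dual of $L^1(\PP;C(M))$. This limit is $\Theta$-invariant and $\cB_{(-\infty,0]}$-measurable.

For a stationary solution we put $\cF_n=\sigma(Y_n)\vee\cB_{(-\infty,n]}$, $n\in\mathbb{Z}$. This is a filtration, because the flow is invertible, and $Y_n$ is admissible at time $n$.

\subsection{Two results from probability}

\begin{theorem}[{\cite[Theorem 1]{CDP}}]\label{decouple}
Let $X_1,\dots,X_N$ be centred, jointly Gaussian vectors. Suppose that $\Var(\sum x_k)\le2\sum\Var(x_k)$ whenever each $x_k$ is a linear functional of $X_k$. Then $\E\prod_kf_k(X_k)\le\prod_k\|f_k(X_k)\|_2$ for all measurable $f_k\ge0$.
\end{theorem}

By martingale convergence, this holds equally for continuous Gaussian processes $X_k$ and bounded $f_k$.

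\begin{theorem}[\cite{MW,PU}]\label{MW}
Let $(X_n)$ be a stationary ergodic sequence, centred, square integrable and adapted to a stationary filtration $(\cF_n)$. Put $S_n=X_1+\dots+X_n$. If $\sum_nn^{-3/2}\|\E[S_n|\cF_0]\|_2<\infty$, then $\sigma^2=\lim\E S_n^2/n$ exists and $n^{-1/2}S_{\lfloor n\cdot\rfloor}\Rightarrow\sigma W$.
\end{theorem}

\section{Regular controls}\label{sec:control}

In this section we drive \eqref{rde} by a control $h$ on $[0,t]$, starting at a point $y$. We say that $h$ \emph{steers} $y$ to $Y_t$, and we call $A_t$ its \emph{action}. The control is \emph{regular in $E$}, where $E\ni h$ is a finite-dimensional space of controls on $[0,t]$, if the endpoint map $E\to M$ is a submersion at $h$. It is \emph{regular} if this holds for some $E$. Since flows are diffeomorphisms, a regular control followed by an arbitrary control is again regular. The first lemma is a standard fact of control theory.

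\begin{lemma}\label{steer}
For all $t>0$ and $y,y'\in M$, some regular control on $[0,t]$ steers $y$ to $y'$.
\end{lemma}

\begin{proof}
Suppose first that $V_0=0$. By Condition \ref{cond} and Krener's argument, there are indices $i_1,\dots,i_e\ge1$ such that $s\mapsto\exp(s_eV_{i_e})\cdots\exp(s_1V_{i_1})y$ has rank $e$ at some $s^0\in\R^e$. By Chow's theorem, finitely many further flows lead from the image of $s^0$ to any prescribed point $z$; see \cite{Jur} for both facts. Running these flows one after another gives controls $h^s$ on $[0,1]$, affine in $s$, whose endpoint map $\Psi(s)$ is a local diffeomorphism at $s^0$ with $\Psi(s^0)=z$.

For general $V_0$, take $z=\exp(-tV_0)y'$ and use the controls $h^s(\cdot/\varepsilon)$, which are constant on $[\varepsilon,t]$. As $\varepsilon\to0$, their endpoint map at time $t$ converges to $\exp(tV_0)\circ\Psi$ in $C^1$ near $s^0$. The inverse function theorem completes the proof.
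\end{proof}

\begin{definition}
We call $g=(g_0,\dots,g_d)$ a \emph{coboundary} if there are $u\in C^\infty(M)$ and $c_0\in\R$ such that $g_0=V_0u+c_0$ and $g_i=V_iu$ for $1\le i\le d$.
\end{definition}

For a coboundary, the chain rule gives $A_t=u(Y_t)-u(Y_0)+c_0t$.

\begin{lemma}\label{rigid}
Suppose that, for some $y_0\in M$, all regular controls on $[0,1]$ that steer $y_0$ to $y_*$ have the same action. Then $g$ is a coboundary.
\end{lemma}

\begin{proof}
Let $\tau=\frac13$, and let $\alpha_*$ be the common action. For each $y$, choose regular controls of duration $\tau$ that steer $y_0$ to $y$ and $y$ to $y_*$, and call their actions $u(y)$ and $q(y)$. By concatenation, every control of duration $\tau$ that steers $y$ to $y'$ has action $\alpha_*-u(y)-q(y')$. Applied to the chosen control from $y_0$ to $y'$, this gives $u(y')=\alpha_*-u(y_0)-q(y')$. Hence every control of duration $\tau$ from $y$ to $y'$ has action
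\[
u(y')-u(y)+u(y_0).
\]
In particular $u(y')$ is the action of \emph{any} such control from $y_0$ to $y'$. As submersions have smooth local sections, $u$ is smooth.

Put $\hat g_0=g_0-V_0u-u(y_0)/\tau$ and $\hat g_i=g_i-V_iu$. The action associated with $\hat g$ vanishes for every starting point and every control of duration $\tau$. By approximation, the same is true of every Lipschitz driving path. For a Lipschitz path $h$ on $[0,2\tau]$ and $s<\tau$, the $\hat g$-actions over $[0,s]$ and $[\tau,\tau+s]$ are therefore equal. If $\dot h=w$ near time $0$ and $\dot h=0$ after time $\tau$, then dividing by $s$ and letting $s\to0$ gives
\[
\hat g_0(Y_0)+\sum_{i=1}^dw_i\hat g_i(Y_0)=\hat g_0(Y_\tau).
\]
The right side is bounded and $w\in\R^d$ is arbitrary, so $\hat g_i=0$ for $i\ge1$. By Lemma \ref{steer} the points $Y_0$ and $Y_\tau$ are arbitrary, so $\hat g_0$ is constant. Since its action vanishes, $\hat g_0=0$.
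\end{proof}

\begin{proposition}\label{doeblin}
There are a finite-dimensional space $E$ of controls on $[0,1]$ and a neighbourhood $\cN$ of $\mathbf{0}$ with the following property. For every non-degenerate Gaussian vector $\xi$ in $E$, there are constants $c_*,v\in(0,1)$ and a probability measure $\nu$ on $M$ such that, for all $y\in M$ and $\mathbf{x}\in\cN$:
\begin{enumerate}[(a)]
\item the law of $\Phi(y,T_\xi\mathbf{x})$ dominates $c_*\nu$;
\item if $g$ is not a coboundary, then $\E\Var\big(\alpha(y,T_\xi\mathbf{x})\,\big|\,\Phi(y,T_\xi\mathbf{x})\big)\ge v$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the following observation. Let $U$ be a closed ball centred at $h$, and let $f:U\to M$ be a $C^1$ map that is a submersion at $h$. Then there is a neighbourhood $O$ of $f(h)$ such that every map sufficiently $C^1$-close to $f$ sends Lebesgue measure on $U$ to a measure dominating a fixed positive multiple of the volume on $O$. To see this, complete $f$ to a local diffeomorphism by adding linear coordinates, change variables, and integrate out the added coordinates.

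We treat the case in which $g$ is not a coboundary; otherwise one argues with a single control instead of two. By Lemmas \ref{steer} and \ref{rigid}, each $y$ is steered to $y_*$ by two regular controls on $[0,1]$ with different actions. Choose a finite-dimensional space in which both are regular. By the implicit function theorem, it contains such a pair for every starting point near $y$. By compactness, one space $E$ then serves for all $y$.

Fix $y$, and let the two controls $h,h'$ have actions $\alpha_1,\alpha_2$ with $|\alpha_1-\alpha_2|=3\delta>0$. By (R2) and the observation, we can find small balls $U\ni h$ and $U'\ni h'$, and a neighbourhood $O$ of $y_*$, such that the following holds for all $(z,\mathbf{x})$ near $(y,\mathbf{0})$. The map $k\mapsto\Phi(z,T_k\mathbf{x})$ sends Lebesgue measure on each of $U,U'$ to a measure dominating $c\,\mathrm{vol}|_O$, and $\alpha(z,T_k\mathbf{x})$ stays within $\delta$ of $\alpha_1$ on $U$ and within $\delta$ of $\alpha_2$ on $U'$.

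Cover $M$ by finitely many of these neighbourhoods of $y$. Intersect the corresponding neighbourhoods of $\mathbf{0}$ and the corresponding sets $O$, and take the smallest of the constants. The density of $\xi$ is bounded below on the finitely many balls, which proves (a).

For (b), let $\psi:M\to\R$ be measurable. At each point of $O$, the value of $\psi$ is at distance at least $\delta/2$ from one of the intervals $[\alpha_j-\delta,\alpha_j+\delta]$. Hence $\E(\alpha-\psi(\Phi))^2\ge c\,\mathrm{vol}(O)\,\delta^2/4$, with $c$ independent of $\psi$, $y$ and $\mathbf{x}$.
\end{proof}

\section{Loss of memory}\label{sec:memory}

\begin{proposition}\label{forget}
There are $\lambda_0,\kappa,c,C>0$ such that the following holds for every integer $L\ge1$ and all $|\lambda|\le\lambda_0$. Let $\eta$ be admissible at time $0$. Let $F(y)=F(y,\omega)$ be jointly measurable, with $|F(y)|\le F^*$, and suppose that $F$ and $F^*$ depend on $\omega$ only through $\cB_{[L,\infty)}$. Then
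\[
\Big\|\E\Big[F(\Phi^\lambda_{0,L}\eta)-F(\Phi^\lambda_{0,L}y_*)\,\Big|\,\eta,\cB_{(-\infty,0]}\Big]\Big\|_2\le C\exp(-cL^\kappa)\,\|F^*\|_4 .
\]
\end{proposition}

\begin{proof}
We may assume that $L$ is large. Fix an integer $\gamma\ge2+(1-H)^{-1}$, and put
\[
\kappa=\frac1{1+\gamma},\qquad N=\lfloor L^\kappa\rfloor,\qquad\ell=N^\gamma .
\]
Then $N\ell\le L$, $N\ell^{-2H}\le1$ and $N\ell^{2H-2}\le N^{-1}$.

Take $E$ and $\cN$ from Proposition \ref{doeblin}, and apply Lemma \ref{split} with $C_0=1$. The processes $B$ and $\bar B$ have the same increments on $(-\infty,0]$ and on $[L,\infty)$. Since $\eta$ is admissible, we may draw it from its conditional law using an independent uniform variable. The $\xi_k$ are then independent of $(\bar B,\eta)$. By Lemma \ref{split}(a) and (R1), $\bar B$ has a lift $\bar{\mathbf{B}}$, and $\mathbf{B}$ is its translation by the sum in \eqref{splitting}.

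Choose $\lambda_0$ and a neighbourhood $\cN'$ of $\mathbf{0}$ so that translation by $t\mapsto\lambda t$ maps $\cN'$ into $\cN$ whenever $|\lambda|\le\lambda_0$. Let $G_k$ be the event that the restriction of $\bar{\mathbf{B}}$ to $[k\ell,k\ell+1]$ lies in $\cN'$. By Lemma \ref{split}(a),(b) and (R1), its probability $\varpi$ is positive and does not depend on $k$ or $L$.

Condition on $(\bar B,\eta)$. Outside the blocks, the flow is then a deterministic map. Across the $k$-th block it is a Markov kernel, driven by $\xi_k$ alone. On $G_k$ this kernel dominates $c_*\nu$, by Proposition \ref{doeblin}(a), so it contracts the total variation distance by the factor $1-c_*$. As $F$ and $F^*$ are determined by $\bar B$, we obtain
\[
\Big|\E\big[F(\Phi^\lambda_{0,L}\eta)-F(\Phi^\lambda_{0,L}y_*)\,\big|\,\bar B,\eta\big]\Big|\le2F^*P,\qquad P=\prod_{k=0}^{N-1}(1-c_*\mathbf{1}_{G_k}).
\]

It remains to estimate $P$. Let $x_k$ be a linear functional of the increments of $\bar B$ in the $k$-th block. By Lemma \ref{kernels}(b) and Lemma \ref{split}(a),(c),
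\[
|\E x_jx_k|\le C\ell^{2H-2}\|x_j\|_2\|x_k\|_2,\qquad j\ne k.
\]
Hence $\Var(\sum x_k)\le(1+CN^{-1})\sum\Var(x_k)\le2\sum\Var(x_k)$, and Theorem \ref{decouple} gives $\E P\le(1-c_*\varpi)^{N/2}$. Since $0\le P\le1$, we have $\|F^*P\|_2\le\|F^*\|_4(\E P)^{1/4}$. Conditioning on the smaller $\sigma$-algebra in the statement finishes the proof.
\end{proof}

\section{The response function}\label{sec:response}

An \emph{observable} is a measurable function $a(y,\omega)$ with the following two properties, for some integer $n_0\ge1$. It depends on $\omega$ only through $\cB_{[0,n_0]}$, and $|a(y,\cdot)|\le a^*$ for a $\cB_{[0,n_0]}$-measurable $a^*$ with moments of all orders. By (R1) and (R3), $\alpha(y,\mathbf{B})$ is an observable, and so is any polynomial in $B_{0,1}$. The Cameron--Martin theorem shows that the moments of $a^*(B^\lambda)$ are bounded locally uniformly in $\lambda$.

Fix a stationary solution and write $a_n=a(Y_n,\theta^n\omega)$. We shall compare $a_0$ with the functional
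\[
F_L(\omega)=a\big(\Phi_{-L,0}(\omega)y_*,\omega\big),
\]
which depends only on the noise in $[-L,n_0]$. Put $b_L(\lambda)=\E F_L(B^\lambda)$.

\begin{lemma}\label{response}
On the ball $|\lambda|\le\lambda_0$, the functions $b_L$ converge to a smooth function $b_a$, and for every $j$,
\[
\|b_L-b_a\|_{C^j}\le C_j\exp(-c_jL^\kappa).
\]
The value $b_a(\lambda)$ is the mean of $a(Y_0,B^\lambda)$ under any stationary solution of the equation driven by $B^\lambda$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{forget} on the interval $[-L,0]$, with $\eta=\Phi^\lambda_{-L-1,-L}y_*$. This gives $|b_{L+1}-b_L|\le C\exp(-cL^\kappa)$ on the ball. Taking instead for $\eta$ the value of a stationary solution at time $-L$ identifies the limit.

Formula \eqref{Stransform}, applied to the functional $F_L(B^\lambda)$, gives $|\nabla^jb_L(\lambda)|\le C_jL^j$. The interpolation inequality $\|f\|_{C^j}\le C_j\|f\|_\infty^{1/2}\|f\|_{C^{2j}}^{1/2}$ then shows that $\|b_{L+1}-b_L\|_{C^j}\le C_j\exp(-c_jL^\kappa)$, and we sum over $L$.
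\end{proof}

We call $b_a$ the \emph{response function} of $a$. It is linear in $a$, and the response function of $\langle Q,\wick{B_{0,1}^{\otimes k}}\rangle$ is $\langle Q,\lambda^{\otimes k}\rangle$. The next proposition is the key estimate of the paper. It shows that each order of vanishing of $b_a$ improves the decay of conditional expectations.

\begin{proposition}\label{decay}
Let $a$ be an observable with $b_a(\lambda)=O(|\lambda|^m)$ as $\lambda\to0$, for an integer $m\ge1$. Then, for every $\varepsilon>0$,
\[
\big\|\E[a_n|\cF_0]\big\|_2\le Cn^\varepsilon\big(n^{H-2}+n^{-m(1-H)}\big),\qquad n\ge1 .
\]
\end{proposition}

\begin{proof}
Let $n$ be large and $L=\lfloor n^\delta\rfloor$, where $0<\delta<1-H$ will be chosen small. Put $I=[n-L,n+n_0]$ and $F=F_L\circ\theta^n$. Proposition \ref{forget}, applied on $[n-L,n]$ with $\eta=Y_{n-L}$, gives
\begin{equation}\label{localize}
\big\|\E[a_n-F|\cF_0]\big\|_2\le C\exp(-cL^\kappa).
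\end{equation}
The variable $F$ is $\cB_I$-measurable and $\|F\|_2\le\|a^*\|_2$. Write $F=\sum_jI_j(f_j)$. Since $Y_0$ is admissible, $\E[F|\cF_0]=\E[F|\cB_{(-\infty,0]}]$.

We use the Mandelbrot--Van Ness representation
\[
B_t=c\int_\R\big[(t-u)_+^{H-1/2}-(-u)_+^{H-1/2}\big]\dd\widetilde W_u .
\]
The $\sigma$-algebra $\mathcal{W}$ generated by the increments of $\widetilde W$ on $(-\infty,0]$ contains $\cB_{(-\infty,0]}$. For $f\in\cH_1(I)$, the conditional expectation of $\int f\cdot\mathrm{d}B$ given $\mathcal{W}$ is the Wiener integral of
\[
\Pi f(u)=c'\int_If(t)(t-u)^{H-3/2}\dd t,\qquad u<0,
\]
where $c'=c(H-\frac12)$. Conditional expectation acts on the $j$-th chaos by the $j$-th tensor power, so
\begin{equation}\label{chaos}
\big\|\E[F|\cF_0]\big\|_2^2\le\big\|\E[F|\mathcal{W}]\big\|_2^2=\sum_{j\ge0}j!\,\|\Pi^{\otimes j}f_j\|^2 .
\end{equation}

We now freeze the kernel at $t=n$. Put $k_n(u)=c'(n-u)^{H-3/2}$, so that $\|k_n\|_{L^2(-\infty,0)}\le Cn^{H-1}$, and let $\Pi'f=k_n\Lambda f$. As a function of $t\in I$, the difference $(t-u)^{H-3/2}-(n-u)^{H-3/2}$ has $C^1$ norm at most $CL(n-u)^{H-5/2}$. Lemma \ref{kernels}(a) therefore gives the operator bounds
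\[
\|\Pi\|+\|\Pi'\|\le CLn^{H-1}\le1,\qquad\|\Pi-\Pi'\|\le CL^2n^{H-2}.
\]
The terms with $j\ge m$ in \eqref{chaos} contribute at most $(CLn^{H-1})^{2m}\|F\|_2^2$. For $j<m$,
\[
\|\Pi^{\otimes j}f_j\|\le j\,\|\Pi-\Pi'\|\,\|f_j\|+\|k_n\|^j\,|\Lambda^{\otimes j}f_j| .
\]
By \eqref{Stransform}, $\Lambda^{\otimes j}f_j=\nabla^jb_L(0)/j!$. This is $O(\exp(-cL^\kappa))$ by Lemma \ref{response}, since $\nabla^jb_a(0)=0$. Together with \eqref{localize}, we have shown that
\[
\big\|\E[a_n|\cF_0]\big\|_2\le C\big(L^2n^{H-2}+L^mn^{-m(1-H)}+\exp(-cL^\kappa)\big).
\]
It suffices to take $\delta\le\varepsilon/(m+2)$.
\end{proof}

\begin{corollary}\label{mixing}
Every stationary solution is mixing, and hence ergodic, under $\Theta$.
\end{corollary}

\begin{proof}
For a bounded observable $a$, Proposition \ref{decay} applied to $a-\E a_0$ with $m=1$ shows that $\E[a_n|\cF_j]\to\E a_0$ in $L^2$ for each fixed $j$. The bounded functions of $Y_{-j}$ and of the increments in $[-j,j]$, for $j\ge1$, are dense in $L^2$. Each of them is $\cF_j$-measurable and is a shift of a bounded observable. The claim follows.
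\end{proof}

\section{Homogenization}\label{sec:main}

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $H\in(\frac14,1)\setminus\{\frac12\}$ and assume Condition \ref{cond}. Let $Y$ solve \eqref{rde} from an arbitrary point $y\in M$, and define $A$ by \eqref{A}. The following statements hold, with limits that do not depend on $y$.
\begin{enumerate}[(i)]
\item There is $b\in C^\infty(\R^d)$ such that, when the driving path is $B^\lambda$, $A_t/t\to b(\lambda)$ almost surely and in $L^1$.
\end{enumerate}
Let the driving path now be $B$, put $\bar A_t=A_t-b(0)t$, and let $T\to\infty$.
\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item If $H<\frac12$, then $T^{-1/2}\bar A_{T\cdot}\Rightarrow\sigma W$ for some $\sigma\ge0$. We have $\sigma=0$ if and only if
\begin{equation}\label{degenerate}
g_j=V_ju+c_j,\qquad j=0,\dots,d,
\end{equation}
for some $u\in C^\infty(M)$ and constants $c_j$. In that case $A_t=u(Y_t)-u(y)+c_0t+\sum_{i\ge1}c_iB^i_t$.
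\item If $H>\frac12$, let $m=\inf\{k\ge1:\nabla^kb(0)\ne0\}$, which may be infinite.
\begin{enumerate}[(a)]
\item If $m(1-H)<\frac12$, then $T^{-H_m}\bar A_{T\cdot}\Rightarrow\frac1{m!}\langle\nabla^mb(0),Z^{(m)}\rangle$.
\item If $m(1-H)=\frac12$, then $(T\log T)^{-1/2}\bar A_{T\cdot}\Rightarrow\sigma W$, where
\[
\sigma^2=\frac2{m!}\big(H(2H-1)\big)^m|\nabla^mb(0)|^2 .
\]
\item If $m(1-H)>\frac12$, then $T^{-1/2}\bar A_{T\cdot}\Rightarrow\sigma W$ for some $\sigma\ge0$. We have $\sigma=0$ if and only if $g$ is a coboundary.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to a stationary solution, and proof of (i).} By (R1) and (R3), the oscillation of $A$ over a unit interval is bounded by a functional of the noise in that interval with moments of all orders. Its maximum over the first $n$ intervals is therefore $O(n^\varepsilon)$ almost surely, for every $\varepsilon>0$. So it suffices to consider integer times, and a shift of the time origin by a fixed integer $L$ affects none of the assertions.

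By Proposition \ref{forget} with $F^*=1$, the law of $(Y_L,(B_{L,L+t})_{t\ge0})$ is within $C\exp(-cL^\kappa)$, in total variation, of the corresponding law for a stationary solution. The process $A_{L+\cdot}-A_L$ is a function of this pair. Letting first $T$ and then $L$ tend to infinity, we see that each convergence in law passes from a stationary solution to the solution started at $y$. So does the almost sure convergence in (i), since the event in question is invariant under shifts.

From now on the solution is stationary. Let $a=\alpha(y,\mathbf{B})$, so that $A_n=a_0+\dots+a_{n-1}$. By Corollary \ref{mixing} and Birkhoff's theorem, $A_n/n\to b_a(0)$ almost surely. Convergence in $L^1$, from any initial point, follows because $A_t/t$ is bounded in $L^2$ for $t\ge1$. The same argument applies to the equation driven by $B^\lambda$, for any $\lambda$, and defines $b(\lambda)$. By Lemma \ref{response}, $b=b_a$ near the origin. Applying that lemma to the shifted equations shows that $b$ is smooth everywhere.

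\medskip
\emph{Step 2: convergence for $H<\frac12$.} Put $\tilde g_0=g_0-b(0)$ and $\tilde g_i=g_i-\partial_ib(0)$. The corresponding integral is $\tilde A_t=\bar A_t-\nabla b(0)\cdot B_t$, and its unit increment $\tilde a$ has response function $O(|\lambda|^2)$. Since $2(1-H)>1$ and $2-H>1$, Proposition \ref{decay} shows that
\[
\chi=\sum_{n\ge0}\E[\tilde a_n|\cF_0]
\]
converges in $L^2$. Following \cite{Gor}, put $D=\tilde a_0+\chi\circ\Theta-\chi$. Then $D$ is $\cF_1$-measurable, $\E[D|\cF_0]=0$, and
\begin{equation}\label{gordin}
\bar A_n=\nabla b(0)\cdot B_n+\sum_{j=0}^{n-1}D\circ\Theta^j+\chi-\chi\circ\Theta^n .
\end{equation}
The first term on the right is of order $n^H=o(n^{1/2})$, uniformly up to time $n$. Also $\max_{j\le n}|\chi\circ\Theta^j|=o(n^{1/2})$ in probability, because $\chi\in L^2$. The invariance principle for martingales with stationary ergodic increments gives the convergence in (ii), with $\sigma^2=\E D^2$.

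\medskip
\emph{Step 3: degeneracy for $H<\frac12$.} If \eqref{degenerate} holds, the chain rule gives the stated formula for $A$, and so $\sigma=0$. Conversely, suppose that $\sigma=0$. Then \eqref{gordin} becomes
\begin{equation}\label{cob}
\tilde A_n=\chi-\chi\circ\Theta^n,\qquad n\ge1 .
\end{equation}
We claim that $\tilde g$ is a coboundary, which implies \eqref{degenerate}. Suppose that it is not. Take $E$ and $\cN$ from Proposition \ref{doeblin}, applied to $\tilde g$, and write $B=\bar B+\xi$ using Lemma \ref{split} with $N=1$. As in Section \ref{sec:memory}, we can arrange that $\xi$ is independent of $(\bar B,Y_0)$.

Let $\xi'$ be a conditionally independent copy of $\xi$ given $(\bar B,Y_0,Y_1)$. Mark with a prime all quantities computed from the initial point $Y_0$ and the noise $\bar B+\xi'$. The primed and unprimed systems have the same law. They also have the same $Y_0$, the same $Y_1$, and the same increments of the noise outside $[0,1]$. Consequently $\chi'=\chi$, since $\chi$ is $\cF_0$-measurable, and $\Delta=\tilde A'_n-\tilde A_n$ does not depend on $n\ge1$. By \eqref{cob},
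\[
\Delta=\chi\circ\Theta^n-(\chi\circ\Theta^n)',\qquad n\ge1 .
\]
Average over $n$ and apply Birkhoff's theorem to each of the two systems. Both averages tend to $\E\chi$, so $\Delta=0$ almost surely. On the other hand, Proposition \ref{doeblin}(b) gives
\[
\E\Delta^2=2\,\E\Var\big(\tilde A_1\,\big|\,\bar B,Y_0,Y_1\big)\ge2v\,\PP\big(\bar{\mathbf{B}}|_{[0,1]}\in\cN\big)>0 .
\]
This contradiction completes the proof of (ii).

\medskip
\emph{Step 4: convergence for $H>\frac12$.} Let $K=\lfloor(2-2H)^{-1}\rfloor$, so that $K$ is the largest $k$ with $H_k\ge\frac12$. Write
\begin{equation}\label{expansion}
\bar A_n=\sum_{k=1}^KS^k_n+R_n,\qquad S^k_n=\frac1{k!}\sum_{j=0}^{n-1}\big\langle\nabla^kb(0),\wick{B_{j,j+1}^{\otimes k}}\big\rangle .
\end{equation}
The increments of $R$ are the shifts of an observable whose response function is $b$ minus its Taylor polynomial of degree $K$. Since $(K+1)(1-H)>\frac12$, Proposition \ref{decay} gives $\|\E[R_n|\cF_0]\|_2\le Cn^{1/2-\varepsilon}$ for some $\varepsilon>0$. By Theorem \ref{MW} and Corollary \ref{mixing},
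\[
n^{-1/2}R_{\lfloor n\cdot\rfloor}\Rightarrow\sigma_RW,\qquad\sigma_R^2=\lim_{n\to\infty}\E R_n^2/n .
\]

In case (c) we have $m>K$, so $\bar A_n=R_n$ and the convergence follows. In case (b) we have $m=K$, so $\bar A_n=S_n^m+R_n$, and Proposition \ref{wick}(b) applies.

In case (a), choose $\beta$ with $\max(\frac12,H_{m+1})<\beta<H_m$. For $m<k\le K$ we have $\|S^k_n\|_2\le Cn^\beta$. As $S^k$ has stationary increments and $\beta>\frac12$, a dyadic decomposition gives $\|\max_{j\le n}|S_j^k|\|_2\le Cn^\beta$. Thus $S^m$ is the only term of \eqref{expansion} that survives division by $n^{H_m}$, and Proposition \ref{wick}(a) applies.

\medskip
\emph{Step 5: degeneracy for $H>\frac12$.} If $g$ is a coboundary, then $\bar A$ is bounded and $\sigma=0$. Otherwise take $E$ and $\cN$ from Proposition \ref{doeblin}. Since $\sum_kk^{-2H}<\infty$, Lemma \ref{split} applies with $\ell=1$ and every $N$, with the same law for the $\xi_k$. Again we take the $\xi_k$ independent of $(\bar B,Y_0)$.

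Given $\bar B$ and $Y_0,Y_1,\dots,Y_N$, the variables $\xi_k$ are still independent, and the conditional law of $\xi_k$ depends only on $(\bar B,Y_k,Y_{k+1})$. Moreover, $\xi_k$ is independent of $(\bar B,Y_k)$. Proposition \ref{doeblin}(b) therefore yields
\[
\Var(A_N)\ge\sum_{k=0}^{N-1}\E\Var\big(a_k\,\big|\,\bar B,Y_k,Y_{k+1}\big)\ge Nv\,\PP\big(\bar{\mathbf{B}}|_{[0,1]}\in\cN\big).
\]
By Lemma \ref{split}, the last probability is positive and independent of $N$. Hence $\sigma=\sigma_R>0$ in case (c).
\end{proof}

\begin{remark}
Let $H<\frac12$, $V_0=0$ and $g_0=0$. In the conversion formula \eqref{CL}, the Skorohod integral has mean zero and the middle term is $O(T^{2H})$. Theorem \ref{main}(i) thus gives $\E U_T/T\to b(0)$. The mean growth of the integral is carried entirely by the non-local term, in contrast with the Brownian case, where that term is absent.
\end{remark}

\subsection{Applications}

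We first apply the theorem to equations with periodic coefficients.

\begin{theorem}[Periodic homogenization]\label{periodic}
Let $V_0,\dots,V_d$ be smooth $\mathbb{Z}^e$-periodic vector fields on $\R^e$ such that the Lie algebra generated by $V_1,\dots,V_d$ spans $\R^e$ at every point. Let $Y$ solve \eqref{rde} from any point. There is a smooth map $b:\R^d\to\R^e$ such that $Y_t/t\to b(\lambda)$ almost surely when the driving path is $B^\lambda$. For the driving path $B$ the following hold as $T\to\infty$.
\begin{enumerate}[(i)]
\item If $\frac14<H<\frac12$, then $T^{-1/2}(Y_{Tt}-b(0)Tt)_{t\le1}$ converges in law to a Brownian motion with a covariance matrix $\Sigma$. We have $\Sigma=0$ if and only if $V_0,\dots,V_d$ commute. If the brackets of $V_0,\dots,V_d$ of length at least two span $\R^e$ at one point, then $\Sigma$ is positive definite.
\item If $\frac12<H<1$, then $T^{-H}\sup_{t\le T}|Y_t-b(0)t-\nabla b(0)B_t|\to0$ in probability.
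\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} on the torus with $g_j=w\cdot V_j$, for $w\in\R^e$. For (ii), subtract $\partial_ib(0)\cdot w$ from $g_i$. The new integral has $m\ge2$, and each of the scales in Theorem \ref{main}(iii) is then $o(T^H)$.

The convergence in (i) follows from \eqref{gordin}, applied to each coordinate, and from the invariance principle for vector-valued martingales. By \eqref{degenerate}, $w\in\ker\Sigma$ if and only if there is a smooth periodic $u$ such that $\varphi(y)=w\cdot y-u(y)$ satisfies
\begin{equation}\label{kernel}
V_j\varphi=c_j,\qquad j=0,\dots,d,
\end{equation}
for some constants $c_j$. All brackets of length at least two annihilate such a function $\varphi$. If these brackets span at one point, then $\varphi$ is constant near that point, so all $c_j$ vanish. Then $\varphi$ is constant everywhere, by the bracket condition, and hence $w=0$.

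Suppose that $\Sigma=0$. Then \eqref{kernel} holds for a map $\varphi:\R^e\to\R^e$ with $\varphi(y)-y$ bounded, and with vectors $c_j\in\R^e$. By the bracket condition, the range of $\nabla\varphi(y)$ is the span of $c_1,\dots,c_d$, for every $y$. This span must be $\R^e$, since $\varphi(y)-y$ is bounded. So $\nabla\varphi$ is invertible, and as it annihilates each $[V_j,V_k]$, these brackets vanish.

Conversely, suppose that the vector fields commute. Then $V_1,\dots,V_d$ span at every point, and their flows act transitively and preserve each $V_j$. A linear relation between the $V_j$ at one point therefore holds everywhere. Choose $e$ of them that form a frame. The dual one-forms $\omega^1,\dots,\omega^e$ are closed, and take constant values on every $V_j$. A non-trivial linear combination of them vanishes nowhere, so it is not exact on the torus. Their classes thus span the first de Rham cohomology group. Hence $w\cdot\mathrm{d}y-\mathrm{d}u$ is a linear combination of the $\omega^l$ for some smooth periodic $u$, which is \eqref{kernel}.
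\end{proof}

\begin{example}[Additive noise]
Consider $\mathrm{d}Y_t=V_0(Y_t)\dd t+\mathrm{d}B_t$ with $V_0$ smooth and periodic, and $\frac14<H<\frac12$. In \eqref{kernel} the function $u$ has constant gradient and is therefore constant. Hence $w\cdot\Sigma w>0$ if and only if $w\cdot V_0$ is not constant. This covers cellular flows and periodic potentials, as well as shear flows, the case studied in \cite{KNR}.
\end{example}

\begin{example}[Incompressible flows]
In Theorem \ref{periodic}, suppose that all the $V_j$ are divergence free, with means $\bar V_j$. The product of Lebesgue measure on the torus with $\PP$ is then a stationary solution. The average of $Y_1-Y_0$ over the initial point equals $\bar V_0+\sum_i\bar V_iB^i_1$; this is clear for smooth driving paths and extends by continuity. Thus $b(\lambda)=\bar V_0+\sum_i\lambda_i\bar V_i$. For $H>\frac12$, each coordinate of $Y_t-\bar V_0t-\sum_i\bar V_iB^i_t$ has $m=\infty$, and so it has Brownian fluctuations on the scale $T^{1/2}$.
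\end{example}

\begin{example}[A non-Gaussian limit]
Let $H>\frac34$ and $\beta\ge1$. On the circle, consider $\mathrm{d}Y_t=-\beta\sin Y_t\dd t+\mathrm{d}B_t$ and $A_t=\int_0^t\sin^2Y_s\dd s$. Fix $\gamma\in(1-H,H)$.

Suppose that the driving path is $B^\lambda$. For smooth periodic $\psi$, the $\gamma$-H\"older norm of $\psi(Y)$ on a unit interval is at most $C((\beta+|\lambda|)^\gamma+\|B\|_{\gamma\text{-H\"ol}})$. By Young's inequality, $\int\psi(Y)\dd B$ over such an interval is $O((\beta+|\lambda|)^\gamma)$ in $L^1$. The integrals $\int\sin Y\dd Y$ and $\int\cos2Y\dd Y$ remain bounded, so the equation gives
\[
\beta\,b(0)\le C\beta^\gamma,\qquad|\lambda|\,|1-2b(\lambda)|\le\beta+C(\beta+|\lambda|)^\gamma .
\]
For large $\beta$ we thus have $b(0)<\frac14$, while $b(\lambda)\to\frac12$ as $\lambda\to\infty$. Since $b$ is bounded and not constant, $b''(\lambda_*)\ne0$ for some $\lambda_*$. For the equation with drift $\lambda_*-\beta\sin y$, the integral $A_t-b'(\lambda_*)B_t$ has $m=2$. By Theorem \ref{main}, after centring and division by $T^{2H-1}$, it converges to a non-zero multiple of the Rosenblatt process.
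\end{example}

\end{document}
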